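\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\def\la{\lambda}
\def\La{\Lambda}
\def\eps{\varepsilon}
\def\si{\sigma}
\def\ka{\kappa}
\def\de{\delta}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\cH{{\cal H}}
\def\Prob{\operatorname{Prob}}
\def\osc{\operatorname{osc}}
\def\dist{\operatorname{dist}}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{The RSK algorithm on a cylinder\\ and limit shapes of Young diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We define a version of the RSK algorithm on a cylinder, which keeps the first $k$ rows of the tableaux and forgets old symbols, and we find an invariant measure for it. From this we obtain an explicit variational formula for the limit shape of the Young diagram of a random permutation, word, or geometric matrix with an arbitrary density. For permutations, the formula is a nearest-point problem in $L^2$ for the square root of the density. In particular, we prove Sj\"ostrand's conjecture on the triangular limit shape.

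{\bf Key words:} RSK algorithm, limit shape, Greene invariants, variational principle.
\end{abstract}

\section{Introduction}

In \cite{KV}, Kerov and Vershik found that the RSK algorithm transforms Bernoulli sequences into the ergodic central measures on the Young graph, the probabilities of the symbols becoming the frequencies of the rows. For a finite alphabet, the link between symbols and rows does not require the Bernoulli measure: Vershik and Tsilevich \cite[Section~4.1]{VT} proved it for every sequence whose symbols have limiting densities. In the continuous case the frequencies vanish, and a diagram with $n$ cells has linear size $\sqrt n$. The corresponding question is how the {\it limit shape} of the diagram is determined by the densities of the symbols. We answer this question for independent samples with an arbitrary density.

The limit shape is known when representation theory gives a formula for the distribution of the diagram. This is so for uniform permutations \cite{VK77,LS}, for uniform words in an alphabet of size proportional to $\sqrt n$ \cite{Biane}, and for matrices of identically distributed geometric variables \cite{Joh}. No such formula is available when the law of a symbol depends on its position in a general way. The basic example is the permutation formed by $n$ independent points of the plane with a density $\rho(x,y)$. Under regularity assumptions, Deuschel and Zeitouni \cite{DZ} found the asymptotics of its first row. Sj\"ostrand \cite{Sj} proved that the whole diagram has a limit shape and that this shape is governed by a variational problem. The integrand of his problem, however, contains an unknown function. He conjectured that the limit shape for the uniform density on the diamond $|x|+|y|<1$ is a triangle, and showed that this conjecture leads to explicit formulas, from which the Vershik--Kerov--Logan--Shepp curve can be recovered. As far as we know, the conjecture has remained open.

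We compute the integrand, simultaneously for permutations, words, and geometric matrices (Theorem~\ref{th:main}). For permutations, the result is that the row lengths $\la_i$ satisfy
$$
\frac1n\sum_{i>r\sqrt n}\la_i\ \longrightarrow\ \min_g\int_{\R^2}(\sqrt\rho-g)^2,
$$
where $g$ ranges over the nonnegative functions with $2\int_\gamma g\sqrt{|dx\,dy|}\le r$ along decreasing curves~$\gamma$ (Theorem~\ref{th:perm}). Sj\"ostrand's conjecture follows, and so does the fact that every convex curve enclosing unit area with the axes is a limit shape.

Our starting point is the approach of \cite{VT}, where the $P$-tableau is treated as a process moving along the Schur--Weyl graph. We change this process in two ways: the tableau is cut to $k$ rows, and symbols are forgotten after a fixed time. The new process computes the largest union of $k$ chains on a cylinder, and it has an explicit invariant measure. Since all points of a cylinder look alike, this gives the local information that the variational problem needs.

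Several ideas come from earlier work. For $k=1$ our process is last passage percolation on a ring, whose invariant measure is well known. Greene invariants on a cylinder were studied in \cite{IMS} for entries that decay along the axis; Theorem~\ref{th:cyl} is a stationary counterpart of the $q$-Whittaker law found there. The use of a stationary ``carrier'' to compute such invariants comes from box-ball systems \cite{KLO}. Lemma~\ref{l:bounds} is a relative of the invariance of passage times under RSK \cite{NY,DOV}, and Lemma~\ref{l:loop} is a Nekrasov equation in the sense of \cite{BGG}. The passage from local to global estimates through monotone surfaces, and the use of the duality between increasing and decreasing subsequences, follow ideas of \cite{Sj}. We prove all these steps in the form in which we need them.

Here is the plan. Section~\ref{sec:model} describes the random matrices. In Section~\ref{sec:cyl}, we introduce the algorithm on a cylinder and find its invariant measure. Section~\ref{sec:main} contains the limit shape theorem; its proof is divided into the lemmas of Sections~\ref{s:size}--\ref{s:mono} and completed in Section~\ref{s:proof}. Section~\ref{sec:perm} deals with words and permutations. The standard facts on row insertion that we use can be found in \cite{Fulton}.

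\section{Shapes of random matrices}\label{sec:model}

By a {\it matrix} we mean a finitely supported function $X:\Z^2\to\{0,1,2,\ldots\}$. We regard it as a poset with $X(i,j)$ points at the site $(i,j)$. The sites are ordered coordinatewise, and the points at one site are ordered linearly. The number of points is denoted by $|X|$. We call $i$ the {\it time} and $j$ the {\it symbol} of a point. The points with a given time form a {\it slice}, which we write as a weakly increasing word, and the concatenation of the slices is the word of~$X$. Row insertion of this word gives a tableau $P(X)$, and the tableau $Q(X)$ records the times at which the cells appear. This is a bijection between matrices and pairs of semistandard tableaux of the same shape.

For a finite poset $X$, let $G_k(X)$ be the largest size of a union of $k$ chains, let $G^*_l(X)$ be the largest size of a union of $l$ antichains, and set $L_k(X)=|X|-G_k(X)$. Adding a point increases each of these numbers by $0$ or~$1$. By Dilworth's theorem, a set is a union of $k$ chains if and only if it contains no antichain with $k+1$ points. By Greene's theorem \cite{Greene}, for a matrix of shape $\la$,
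$$
G_k(X)=\la_1+\ldots+\la_k,\qquad G^*_l(X)=\la'_1+\ldots+\la'_l,
$$
where $\la'_j$ are the column lengths. Thus $L_k(X)$ is the number of cells below the $k$th row.

\begin{definition}\label{def:model}
Let $\rho\ge0$ be an integrable function on $\R^2$. Let $N$ run over a sequence tending to infinity, and let $\eps_1(N),\eps_2(N)$ be positive numbers with limits $\eps_1,\eps_2\in[0,\infty)$. Divide the plane by a grid into {\it tiles} $C_{ij}$ of width $\eps_1(N)/N$ and height $\eps_2(N)/N$. The {\it random matrix with density~$\rho$} is the matrix $X_N$ whose entries are independent geometric variables on $\{0,1,\ldots\}$ with means $\mu_{ij}=N^2\int_{C_{ij}}\rho$.
\end{definition}

As we will see in Section~\ref{sec:perm}, the case $\eps_1=0$ corresponds to words, and the case $\eps_1=\eps_2=0$ to permutations.

We can place the points of $X_N$ in their tiles so that all abscissas are distinct, all ordinates are distinct, and the order of $X_N$ is the coordinatewise order of the plane: in each vertical and each horizontal strip of tiles, arrange the points increasingly. We use this realization without further comment.

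A {\it polygon} will mean a bounded open convex polygon $R$, and $|R|$ is its area. Let $X_N[R]$ be the restriction of $X_N$ to the tiles contained in~$R$. Denote by $\E_c$ the expectation in the model where $\rho$ is replaced on $R$ by a constant~$c$. Geometric variables can be coupled monotonically, so
\begin{equation}\label{couple}
\bigl|\E\,G_k(X_N[R])-\E_c\,G_k(X_N[R])\bigr|\le N^2\int_R|\rho-c|.
\end{equation}
By the Efron--Stein inequality,
\begin{equation}\label{var}
\operatorname{Var}G_k(X_N[R])\le\sum_{i,j}\mu_{ij}(1+\mu_{ij})=o(N^4),
\end{equation}
because $\sum\mu_{ij}=O(N^2)$ and $\max\mu_{ij}=o(N^2)$. Both estimates also hold for $G^*_k$ and for the number of points.

\section{The RSK algorithm on a cylinder}\label{sec:cyl}

Fix positive integers $\tau$, $d$, and $k$.

\begin{definition}
The {\it cylinder} is the quotient of $\Z^2$ by the translation $(\tau,-d)$, with the induced order. We identify it with $\Z\times\{1,\ldots,d\}$; then
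$$
(i,j)\preceq(i',j')\iff (i\le i'\text{ and }j\le j')\quad\text{or}\quad i'\ge i+\tau .
$$
For a matrix with symbols in $\{1,\ldots,d\}$, we write $G^\circ_k$ for the largest size of a union of $k$ chains in this order.
\end{definition}

Translations are automorphisms of the cylinder. On any $\tau$ consecutive slices, its order coincides with the planar one.

\begin{definition}
A {\it state} is a matrix $V$ on $\tau$ consecutive slices, with symbols in $\{1,\ldots,d\}$, whose shape has at most $k$ rows. Write $V=(o,V_-)$, where $o$ is the oldest slice. A {\it step} of the algorithm reads the next slice $x$ and replaces $V$ by the state $V'$ whose tableaux $P(V')$, $Q(V')$ consist of the first $k$ rows of $P(V_-,x)$, $Q(V_-,x)$. The {\it output} of the step is the slice $y$ formed by the symbols of $o$ together with the symbols cut off from $P(V_-,x)$.
\end{definition}

\noindent{\bf Example.} Let $\tau=d=2$ and $k=1$. If $V=(\emptyset,2)$ and $x=1$, then $P(V_-,x)$ is a single column, so $V'=(1,\emptyset)$ and $y=2$. The new symbol has inherited the time of the symbol it bumped.
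\smallskip

We first show that cutting off the lower rows loses no information about unions of $k$ chains.

\begin{lemma}\label{l:bounds}
Fix $k$ constraints, each of the form ``all times are at most $i$'' or ``all symbols are at most $j$''. Let $G$ be the largest total size of $k$ disjoint, possibly empty, chains of a planar matrix $X$ that satisfy these constraints, one each. Then $G$ depends only on the first $k$ rows of $P(X)$ and $Q(X)$.
\end{lemma}

\begin{proof}
Let the time bounds be $i_1\le\ldots\le i_e$, and let the symbol bounds be $j_{e+1}\ge\ldots\ge j_k$. Add new symbols $z_1>\ldots>z_k$ to the alphabet. The symbols $z_1,\ldots,z_e$, called {\it large}, exceed all integers, and $j_h<z_h<j_h+1$ for $h>e$. For each $h$, put a block of $M>|X|$ copies of $z_h$ into the word of~$X$. The block goes right after the symbols with times at most $i_h$ if $h\le e$, and at the end of the word if $h>e$; the blocks appear in the order $1,\ldots,k$.

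A weakly increasing subsequence of the new word meets at most one block. An optimal family of $k$ such subsequences meets all the blocks, since $M>|X|$. A chain of $X$ can be joined to the $h$th block exactly when it satisfies the $h$th constraint. Hence the first $k$ rows of the tableau of the new word contain $kM+G$ cells.

Now follow the insertion of this word. Large symbols stay at the ends of the rows and do not influence the other symbols. Suppose that a symbol of $X$ creates a cell in row $n$ of the tableau of ordinary symbols. Then the leftmost large symbol of row $n$, if there is one, is bumped and inserted among the large symbols of the lower rows; nothing else happens to the large symbols. So the lists of large symbols in the first $k$ rows are determined by the order and the times in which the cells of the first $k$ rows are created, that is, by the first $k$ rows of~$Q(X)$. Just before the blocks with $h>e$ are inserted, the first $k$ rows consist of those of $P(X)$ followed by these lists. The effect of the remaining insertions on the first $k$ rows depends only on these rows.
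\end{proof}

\begin{lemma}\label{l:opt}
Consider a step of the algorithm, and let $Y$ be any matrix on the cylinder whose times are later than that of~$x$. Then
$$
G^\circ_k(V,x,Y)=|o|+G^\circ_k(V',Y).
$$
\end{lemma}

\begin{proof}
The points of $o$ precede all points of $x$ and $Y$. Hence an antichain meeting $o$ lies in $V$ and has at most $k$ points. By Dilworth's theorem, $o$ can be added to any union of $k$ chains in $(V_-,x,Y)$, so $G^\circ_k(V,x,Y)=|o|+G^\circ_k(V_-,x,Y)$.

Take $k$ disjoint chains in $(V_-,x,Y)$. The part of each chain in $(V_-,x)$ is a planar chain. If the first point of the chain in $Y$ is $(i,j)$, then this part has all symbols at most $j$ or all times at most $i-\tau$, as one sees by looking at its last point. Conversely, any planar chain with either property can be continued by $(i,j)$. To a chain that misses $Y$ we assign a vacuous constraint. By Lemma~\ref{l:bounds}, these parts can be replaced by disjoint chains in $V'$ with the same constraints and at least the same total size. The argument is symmetric in $(V_-,x)$ and $V'$, so $G^\circ_k(V_-,x,Y)=G^\circ_k(V',Y)$.
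\end{proof}

In the next lemma, states that differ by a shift of time are identified.

\begin{lemma}\label{l:bij}
The map $(V,x)\mapsto(V',y)$ is a bijection of the set of pairs consisting of a state and a slice. It preserves the total multiset of symbols.
\end{lemma}

\begin{proof}
The second claim is clear. Only finitely many pairs have a given multiset of symbols, so it is enough to recover $(V,x)$ from $(V',y)$.

Insertion of $x$ adds a horizontal strip, so the part cut off from $P(V_-,x)$ is one row~$y_0$. The corresponding row of $Q(V_-,x)$ is filled with the time of~$x$. Thus $V'$ determines $Q(V_-)$, and in particular the length $\nu$ of its $k$th row. Also, $V'$, $y$, and $y_0$ together determine $(V,x)$. It remains to find~$y_0$. If $\nu=0$, then $y_0$ is empty.

Let $\nu>0$, and let $c_1\le\ldots\le c_\nu$ be the $k$th row of $P(V_-)$. By the row bumping lemma, the symbols entering this row during the insertion of $x$ land at strictly increasing positions. Hence $y_0$ is a subword of $c_1\ldots c_\nu$. The symbols of $V_-$ not exceeding $c_1$ contain a strictly decreasing subsequence of length~$k$, since their tableau has $k$ rows. As $V$ has at most $k$ rows, all symbols of $o$ are at most~$c_1$. Therefore $y=oy_0$ as weakly increasing words.

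Let $z_1,\ldots,z_\nu$ be the first $\nu$ entries of the $k$th row of $P(V')$. Call a number $n\le\min(\nu,|y|)$ {\it good} if the last $n$ symbols of $y$ are strictly greater than $z_1,\ldots,z_n$, respectively. Numbers smaller than a good number are good. The number $n=|y_0|$ is good, because the columns of $P(V_-,x)$ strictly increase. We claim that $n+1$ is not good. Suppose that $n+1\le\min(\nu,|y|)$, and let $h\le n+1$ be the first position of the $k$th row from which nothing was bumped. Then $z_h=c_h$, and $y_0$ begins with $c_1\ldots c_{h-1}$. The $h$th of the last $n+1$ symbols of $y$ is $c_{h-1}$ if $h>1$, and is the last symbol of $o$ if $h=1$. In both cases it is at most~$z_h$. So $|y_0|$ is the largest good number, which is determined by $(V',y)$.
\end{proof}

\begin{theorem}\label{th:cyl}
Let $X$ be a matrix on $\{1,\ldots,T\}\times\{1,\ldots,d\}$ with independent entries, $\Prob(X(i,j)=n)=(1-\xi_j)\xi_j^n$, where $0<\xi_j<1$. Let $m$ be the mean of $|\la|$ for the probability measure on diagrams with at most $k$ rows that is proportional to the product of Schur functions $s_\la(\xi_1,\ldots,\xi_d)\,s_\la(1^\tau)$. Then
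$$
\frac T\tau\,m\le\E\,G^\circ_k(X)\le\Bigl(\frac T\tau+1\Bigr)m .
$$
\end{theorem}

\begin{proof}
Let $\pi$ be the probability measure on states proportional to $\prod\xi_j^{V(i,j)}$. By Lemma~\ref{l:bij}, if $V$ has law $\pi$ and $x$ is an independent slice of $X$, then $(V',y)$ has the same law as $(V,x)$. So $\pi$ is invariant. By the RSK correspondence, the mean size of a state is~$m$. Since $s_\la$ is a symmetric function, each of the $\tau$ slices of a state has mean size~$m/\tau$.

Take a state $V_0$ with law $\pi$ and times $1-\tau,\ldots,0$, independent of $X$, and let the algorithm read~$X$. Denote by $o_1,\ldots,o_T$ the forgotten slices and by $V_T$ the final state. Lemma~\ref{l:opt} gives
$$
G^\circ_k(V_0,X)=|o_1|+\ldots+|o_T|+|V_T| .
$$
The mean of the right-hand side is $(T/\tau+1)m$. Finally, $0\le G^\circ_k(V_0,X)-G^\circ_k(X)\le|V_0|$.
\end{proof}

From now on, all $\xi_j$ are equal to $\mu/(1+\mu)$, so that the entries have mean~$\mu$. We call
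$$
D=\mu\tau d-m
$$
the {\it defect}. By Theorem~\ref{th:cyl}, the ratio $D/(\tau d)$ is the mean number of points per site missed by $k$ optimal chains on a long cylinder. In particular, $D$ is nonnegative and nonincreasing in~$k$.

\begin{corollary}\label{cor:plane}
Let $X_B$ be a planar matrix with independent geometric entries of mean $\mu$ on a finite set $B\subset\Z^2$.

{\rm(a)} If $B$ projects injectively into $T$ consecutive slices of the cylinder, then $\E\,G_k(X_B)\le(T/\tau+1)m$.

{\rm(b)} If $B$ lies in a $\tau\times d$ rectangle of sites, then $\E\,L_k(X_B)\le|B|\,D/(\tau d)$.
\end{corollary}

\begin{proof}
The projection sends chains to chains, which proves~(a). In case (b), it identifies $B$ with its image as a poset. Take an optimal union of $k$ chains on the cylinder with $T$ slices. In each of the $Td-O(1)$ translates of $B$ lying there, it misses at least $\E\,L_k(X_B)$ points on average. Each site belongs to at most $|B|$ translates, and the mean total number of missed points is at most $TD/\tau$. Let $T\to\infty$.
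\end{proof}

\section{The variational principle}\label{sec:main}

Denote by $\cH_r$ the set of functions $u:\R^2\to[0,r]$ that are nonincreasing in $x$ and nondecreasing in~$y$. The level lines of such a function represent a family of chains. A function monotone in each variable is measurable and almost everywhere Fr\'echet differentiable \cite{CC}; below, $u_x$ and $u_y$ are its pointwise derivatives. For $c,p,q\ge0$, set
\begin{equation}\label{U}
U(c,p,q)=\Bigl(\sqrt{c\,(1-\eps_1p)_+(1-\eps_2q)_+}-\sqrt{(1+\eps_1\eps_2c)\,pq}\,\Bigr)_+^2,
\end{equation}
where $t_+=\max(t,0)$. Note that $U=0$ if $\eps_1p+\eps_2q\ge1$.

\begin{theorem}\label{th:main}
Let $\la$ be the shape of the random matrix with density~$\rho$. For every $r>0$,
$$
\frac1{N^2}\sum_{i>rN}\la_i\ \longrightarrow\ A(r):=\min_{u\in\cH_r}\int_{\R^2}U(\rho,-u_x,u_y)
$$
in probability, and the minimum is attained. Consequently, $A$ is convex, and $\la_{\lceil rN\rceil}/N\to-A'(r)$ in probability wherever $A$ is differentiable.
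\end{theorem}

The next three subsections prepare the proof. In Section~\ref{s:size}, the function $U$ is extracted from the asymptotics of the defect. Section~\ref{s:local} turns this into estimates for chains and antichains in small polygons, and Section~\ref{s:mono} contains two deterministic lemmas on monotone functions.

\subsection{Asymptotics of the defect}\label{s:size}

Let $k<\min(\tau,d)$, and let $\la$ be distributed as in Theorem~\ref{th:cyl}. By the hook-content formula, the law of the integers $n_i=\la_i+k-i$, $1\le i\le k$, is proportional to
\begin{equation}\label{gas}
\prod_{i<j}(n_i-n_j)^2\prod_i\Bigl(\frac\mu{1+\mu}\Bigr)^{n_i}\frac{(\tau-k+n_i)!\,(d-k+n_i)!}{n_i!^2}.
\end{equation}
Set
$$
\Pi(w)=\prod_{i=1}^k\frac{w+n_i+1}{w+n_i},\qquad\tau_w=\tau-k-w,\qquad d_w=d-k-w.
$$

\begin{lemma}\label{l:loop}
For every $w>0$,
$$
D=w\,(\mu\tau_w+\mu d_w-k-w)+\E\Bigl[(1+\mu)w^2\,\Pi(w)+\frac{\mu\tau_wd_w}{\Pi(w)}\Bigr].
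$$
\end{lemma}

\begin{proof}
Expand the rational function in the square brackets into partial fractions. At infinity,
\begin{align*}
\Pi(w)&=1+\frac kw-\frac{|\la|}{w^2}+O(w^{-3}),\\
\frac1{\Pi(w)}&=1-\frac kw+\frac{k^2+|\la|}{w^2}+O(w^{-3}).
\end{align*}
So the polynomial part is $\mu\tau d-|\la|-w(\mu\tau_w+\mu d_w-k-w)$, and we must check that the simple fractions cancel in the mean. All sums converge absolutely, since the weights~\eqref{gas} decay exponentially and the residues grow polynomially.

The poles of the first term correspond to the cells that can be removed from~$\la$, and those of the second term to the cells that can be added to its first $k$ rows. Consider two diagrams that differ by one cell, with $n_i=n$ and $n_i=n-1$, and let $\theta=\prod_{j\ne i}\frac{n_j-n+1}{n_j-n}$. At $w=-n$, the residue of the first term for the larger diagram is $(1+\mu)n^2\theta$. The residue of the second term for the smaller diagram is $-\mu(\tau-k+n)(d-k+n)/\theta$. By~\eqref{gas}, the ratio of the probabilities of these diagrams is
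$$
\frac\mu{1+\mu}\cdot\frac{(\tau-k+n)(d-k+n)}{n^2\theta^2},
$$
so the two contributions cancel.
\end{proof}

Now fix $c>0$ and put $\tilde c=1+\eps_1\eps_2c$. Given $a,b>0$, let $t_0=\min(a/\eps_1,b/\eps_2)\le\infty$. For real $t\in[0,t_0]$ and $\ka\ge0$, set
\begin{gather*}
a_t=a-\eps_1t,\qquad b_t=b-\eps_2t,\\
\Gamma(t)=c\,(\eps_2a_t+\eps_1b_t)+2\sqrt{c\tilde c\,a_tb_t}-t,\qquad
F(a,b,\ka)=\sup_t\,(t-\ka)_+\Gamma(t)_+ .
\end{gather*}
The function $F$ is homogeneous of degree $2$, and it is continuous and nonincreasing in~$\ka$.

\begin{lemma}\label{l:defect}
Let $\ka>0$ and
\begin{equation}\label{scale}
\mu=c\,\eps_1(N)\eps_2(N),\quad \tau=\Bigl\lceil\frac{aN}{\eps_1(N)}\Bigr\rceil,\quad d=\Bigl\lceil\frac{bN}{\eps_2(N)}\Bigr\rceil,\quad k=\lceil\ka N\rceil .
\end{equation}
Then $D/N^2\to F(a,b,\ka)$.
\end{lemma}

\begin{proof}
We may assume that $\ka<t_0$; the other case then follows from the monotonicity of $D$ in $k$, since $F=0$ for $\ka\ge t_0$. Put $w=(t-\ka)N$ with $\ka<t<t_0$.

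The measure~\eqref{gas} is an orthogonal polynomial ensemble. So it is determinantal with a symmetric kernel, and the occupation numbers of distinct integers are negatively correlated. Since $\log\Pi(w)=\sum_i\log(1+\frac1{w+n_i})$ has summands in $[0,1/w]$, its variance is at most $k/w^2\to0$. The functions $t\mapsto\E\log\Pi(w)$ are uniformly Lipschitz on compact subsets of $(\ka,t_0)$. Also $1\le\Pi(w)\le(w+k)/w$, because the $n_i$ are distinct.

Thus every subsequence has a further subsequence along which $D/N^2$ tends to some $\ell\ge0$, and $\Pi(w)$ tends in probability to a nonrandom continuous function $\psi(t)$ with $1\le\psi(t)\le t/(t-\ka)$. In the limit, Lemma~\ref{l:loop} becomes
$$
\ell=(t-\ka)\Gamma(t)+\Delta(t)^2,\qquad\text{where}\quad\Delta(t)=(t-\ka)\sqrt{\tilde c\,\psi(t)}-\sqrt{c\,a_tb_t/\psi(t)} .
$$
Hence $\ell\ge F$, with equality if $\Delta$ has a zero. If $\Delta$ has no zero, then it is positive everywhere, being positive for $t$ close to~$t_0$. In this case $\Delta(t)^2\le\tilde c\,t(t-\ka)$, and letting $t\to\ka$ we get $\ell=0\le F$.
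\end{proof}

\begin{lemma}\label{l:legendre}
For all $p,q\ge0$,
$$
\sup_{a,b>0}\frac{F(a,b,pa+qb)}{ab}=U(c,p,q).
$$
\end{lemma}

\begin{proof}
Let $\ka=pa+qb$. If $\eps_1p+\eps_2q\ge1$, then $\ka\ge t_0$ and both sides vanish. So assume that $\eps_1p+\eps_2q<1$. Consider the quadratic form
$$
M(z)=(\eps_2a_t+\eps_1b_t+\eps_1\eps_2t)\,z_1^2+2\sqrt{a_tb_t}\,z_1z_2-t\,z_2^2,
$$
whose determinant is $-ab$, and the vectors
$$
e=\bigl(\sqrt c,\sqrt{\tilde c}\,\bigr),\qquad e'=\bigl(\sqrt{pq},\sqrt{(1-\eps_1p)(1-\eps_2q)}\,\bigr).
$$
Then $U=\det(e,e')_+^2$ and $M(e)=\Gamma(t)$. The inequality
\begin{equation}\label{amgm}
2\sqrt{a_tb_t}\,e'_1e'_2\le p(1-\eps_2q)\,a_t+q(1-\eps_1p)\,b_t
\end{equation}
gives $M(e')\le\ka-t$. Writing $M(\cdot,\cdot)$ for the associated bilinear form, we have the Gram identity
\begin{equation}\label{gram}
-M(e)M(e')=ab\,\det(e,e')^2-M(e,e')^2 .
\end{equation}
The polynomial $\zeta\mapsto M((1,\zeta))$ is concave and is nonnegative at~$0$. Hence, in the positive quadrant, a vector with $M>0$ has a smaller slope than a vector with $M<0$.

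If $t>\ka$ and $\Gamma(t)>0$, then $M(e)>0>M(e')$, so $\det(e,e')>0$. By~\eqref{gram}, $(t-\ka)\Gamma(t)\le ab\,U$. Thus the supremum is at most~$U$.

For the converse, we may assume that $U>0$. We may also assume that $p,q>0$, since the supremum is nonincreasing in $p,q$ and $U$ is continuous. For a parameter $t>0$, choose $a,b$ so that $a_t=q(1-\eps_1p)$ and $b_t=p(1-\eps_2q)$. Then~\eqref{amgm} is an equality, and $M(e,e')$ is a positive constant minus $t(e_2e'_2-\eps_1\eps_2e_1e'_1)$. The last bracket is positive, because $e'_2/e'_1>e_2/e_1>\sqrt{\eps_1\eps_2}$. So we can choose $t>0$ with $M(e,e')=0$. By~\eqref{gram}, $M(e)$ and $M(e')$ have opposite signs, and comparison of slopes shows that $M(e)>0$. Therefore $(t-\ka)_+\Gamma(t)_+=ab\,U$.
\end{proof}

\subsection{Local estimates}\label{s:local}

For a polygon $R$ and $\ka>0$, set
$$
\beta_c(R,\ka)=\sup_{z\in\R^2,\ \de>0}\ \limsup_{N\to\infty}\frac{\E_c\,G_{\lceil\de\ka N\rceil}(X_N[z+\de R])}{N^2\de^2|R|},
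$$
and define $\beta^*_c(R,\ka)$ in the same way with $G^*$ in place of~$G$. We write $\osc_R$ for the oscillation of a function on~$R$.

\begin{proposition}\label{prop:local}
Let $c,p,q,p^*,q^*\ge0$ and $\eta>0$.

{\rm(a)} There exist a polygon $R$ and a rational $\ka>\osc_R(qy-px)$ such that
$$
\beta_c(R,\ka)\le c-U(c,p,q)+\eta .
$$

{\rm(b)} There exist a polygon $R$ and a rational $\ka>\osc_R(p^*x+q^*y)$ such that
$$
\beta^*_c(R,\ka)\le U(c,p,q)+pq^*+qp^*+\eta .
$$
\end{proposition}

\begin{proof}
Assume that $c>0$, the other case being trivial. The bounds below are invariant under translations and dilations, so we write them for $z=0$, $\de=1$.

(a) By Lemma~\ref{l:legendre}, choose $a,b$ with $F(a,b,pa+qb)\ge ab\,(U-\eta/2)$. Let $\zeta=(q,p)$, or $\zeta=(1,1)$ if $p=q=0$. Let $R$ be the parallelogram spanned by $(a,-b)$ and a large multiple of~$\zeta$. Then $\osc_R(qy-px)=pa+qb$.

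Take the cylinder~\eqref{scale}. In the coordinates of the plane, its period is a vector $(a',-b')$ with $a'\ge a$ and $b'\ge b$. So the tiles contained in $R$ project to it injectively. The image of the site $(i,j)$ has time $i+\tau\lfloor(j-1)/d\rfloor$. Since $\osc_R(x/a+y/b)=|R|/(ab)$, the image lies in $T$ consecutive slices with $T/\tau\le|R|/(ab)+1+o(1)$. Corollary~\ref{cor:plane}(a) and Lemma~\ref{l:defect} yield
$$
\beta_c(R,\ka)\le\Bigl(1+\frac{2ab}{|R|}\Bigr)\Bigl(c-\frac{F(a,b,\ka)}{ab}\Bigr).
$$
It remains to take $|R|$ large and $\ka$ close to $pa+qb$.

(b) Let $R$ lie in the rectangle $R_0=\{|x|<a/2,\ |y|<b/2\}$. A chain and an antichain share at most one point, so $G^*_l\le kl+L_k$. By Corollary~\ref{cor:plane}(b) and Lemma~\ref{l:defect},
\begin{equation}\label{dual}
\beta^*_c(R,\ka)\le\frac{\ka\ka'}{|R|}+\frac{F(a,b,\ka')}{ab}
\end{equation}
for every $\ka'>0$, and by continuity for $\ka'=0$.

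If $p^*,q^*>0$, take $a=q^*$, $b=p^*$, $\ka'=pq^*+qp^*$, and $R=R_0\cap\{|p^*x+q^*y|<h\}$. The last term of~\eqref{dual} is at most $U(c,p,q)$ by Lemma~\ref{l:legendre}. For small $h$ the oscillation equals $2h$, and $|R|\sim2h$ as $h\to0$. So $\ka/|R|$ can be made arbitrarily close to~$1$.

If, say, $p^*=0$, take $R=R_0$ and $\ka'=2\sqrt{cab}$. Since $U(c,\sqrt{cb/a},\sqrt{ca/b})=0$, Lemma~\ref{l:legendre} shows that $F(a,b,\ka')=0$. For $\ka$ close to $q^*b$, the right-hand side of~\eqref{dual} is close to $2q^*\sqrt{cb/a}$, which is small when $a/b$ is large.
\end{proof}

\subsection{Lemmas on monotone functions}\label{s:mono}

Let $\cH^*_s$ be the set of functions $v:\R^2\to[0,s]$ that are nondecreasing in both variables.

\begin{lemma}\label{l:height}
Let $S_N$ be finite planar sets, each with distinct abscissas and distinct ordinates. Assume that $S_N$ is a union of $k_N$ chains and $k_N/N\to r$. After passing to a subsequence, there is a function $u\in\cH_r$ with the following property. If $u$ has a differential $du_z$ at a point $z$, and $\ka>\osc_Rdu_z$ for a polygon $R$, then for every sufficiently small $\de>0$ and all large $N$, the set $S_N\cap(z+\de R)$ is a union of at most $\de\ka N$ chains.

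The same holds for antichains, with $\cH^*_r$ in place of~$\cH_r$.
\end{lemma}

\begin{proof}
Let $Nu_N(x,y)$ be the largest size of an antichain of $S_N$ in the quadrant $\{x'\ge x,\ y'\le y\}$. Points of $S_N$ with the same value of $u_N$ form a chain. So for every set $K$, the intersection $S_N\cap K$ is a union of at most $N\osc_Ku_N+1$ chains.

Pass to a subsequence along which $u_N$ converges at all rational points, and set $u=\limsup u_N\in\cH_r$. By monotonicity, the values of $u_N$ on a bounded set $K$ are squeezed between its values at nearby nodes of a finite rational grid. Hence $\limsup\osc_Ku_N$ is at most the oscillation of $u$ on any neighborhood of the closure of~$K$. For $K=z+\de R$ and its $\de^2$-neighborhood, this oscillation is $\de\osc_Rdu_z+o(\de)$, which is less than $\de\ka$ for small~$\de$. For antichains, apply the reflection $x\mapsto-x$.
\end{proof}

\begin{lemma}\label{l:jacobian}
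If $u\in\cH_r$ and $v\in\cH^*_s$, then $\int(|u_x|v_y+u_yv_x)\le rs$.
\end{lemma}

\begin{proof}
Let $u,v$ be smooth. Add $\de(\arctan y-\arctan x)$ to $u$ and $\de(\arctan y+\arctan x)$ to~$v$. The map $(u,v)$ becomes injective, since comparable points are separated by $v$ and incomparable ones by~$u$. The integrand is the absolute value of its Jacobian, so the integral is at most $(r+2\pi\de)(s+2\pi\de)$. Let $\de\to0$.

In the general case, convolve $u$ and $v$ with a standard smooth approximate identity. By monotonicity, the absolute values of the derivatives of the convolutions are at least the convolutions of $|u_x|,u_y,v_x,v_y$. The latter converge almost everywhere, and Fatou's lemma applies.
\end{proof}

\subsection{Proof of the variational principle}\label{s:proof}

By~\eqref{var}, every subsequence of indices has a further subsequence along which the following holds almost surely:
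\begin{itemize}\itemsep=-1mm
\item the counting measure of $X_N$, divided by $N^2$, converges weakly to $\rho$, together with its total mass;
\item for all rational $\ka>0$ and all polygons $R$, the numbers $G_{\lceil\ka N\rceil}(X_N[R])$ and $G^*_{\lceil\ka N\rceil}(X_N[R])$ differ from their means by $o(N^2)$.
\end{itemize}
The second property is obtained first for polygons with rational vertices, and extends to all polygons by the first one. Fix a realization with these properties and put $k=\lceil rN\rceil$. It suffices to show that every limit point $\alpha$ of $L_k(X_N)/N^2$ equals the minimum in the theorem.

Let $l=\la_k$, so that $l\le|X_N|/k=O(N)$. The first $l$ columns of $\la$ consist of a $k\times l$ rectangle and all the cells below it:
\begin{equation}\label{corner}
G^*_l(X_N)=kl+L_k(X_N).
\end{equation}
Let $S_N$ be an optimal union of $k$ chains in $X_N$, and let $S^*_N$ be an optimal union of $l$ antichains. Passing to a subsequence, we may assume that $L_k(X_N)/N^2\to\alpha$, that $l/N\to s$, and that the normalized counting measures of $S_N$ and $S^*_N$ converge weakly. Their limits have densities $\si,\si^*\le\rho$, and by~\eqref{corner},
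\begin{equation}\label{masses}
\int(\rho-\si)=\alpha,\qquad\int\si^*=rs+\alpha .
\end{equation}
Let $u\in\cH_r$ and $v\in\cH^*_s$ be the functions given by Lemma~\ref{l:height} for $S_N$ and~$S^*_N$.

Let $z$ be a Lebesgue point of $\rho,\si,\si^*$ at which $u$ and $v$ are differentiable, and put $c=\rho(z)$. Take a polygon $R$ and a rational $\ka>\osc_Rdu_z$. The tiles meeting the boundary of a polygon contain $o(N^2)$ points. So for small rational $\de$, Lemma~\ref{l:height} and~\eqref{couple} give
$$
\int_{z+\de R}\si\le\de^2|R|\,\beta_c(R,\ka)+\int_{z+\de R}|\rho-c| .
$$
Letting $\de\to0$, we obtain $\si(z)\le\beta_c(R,\ka)$. In the same way, $\si^*(z)\le\beta^*_c(R,\ka)$ for rational $\ka>\osc_Rdv_z$. By Proposition~\ref{prop:local}, at almost every point
\begin{align}
\rho-\si&\ge U(\rho,-u_x,u_y),\label{one}\\
\si^*&\le U(\rho,p,q)+p\,v_y+q\,v_x\qquad\text{for all }p,q\ge0.\label{two}
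\end{align}

Take an arbitrary $\tilde u\in\cH_r$ and use~\eqref{two} with $p=-\tilde u_x$, $q=\tilde u_y$. Integrating both inequalities and applying~\eqref{masses} and Lemma~\ref{l:jacobian}, we get
$$
\int U(\rho,-u_x,u_y)\le\alpha\le\int U(\rho,-\tilde u_x,\tilde u_y).
$$
Hence the minimum is attained at $u$ and equals~$\alpha$.

Finally, the sequence $L_k(X_N)$ is convex in $k$, with differences $-\la_k$. So $A$ is convex, and the slopes converge wherever $A$ is differentiable. This completes the proof of Theorem~\ref{th:main}.

\smallskip\noindent{\bf Remarks.}
Inequality~\eqref{one} has turned out to be an equality, so $U(\rho,-u_x,u_y)$ is the density of the points missed by the optimal chains. The proofs of \eqref{one} and \eqref{two} also apply to $o(N)$ chains or antichains, when $u=0$ or $v=0$, and give $\si=0$ or $\si^*=0$. Thus no area escapes along the axes.

If $\eps_1=\eps_2=1$ and $c\to\infty$, the rescaled entries become exponential. For $p+q\le1$, the collected fraction of the weight, $1-U/c$, tends to
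$$
\Bigl(\sqrt{p(1-q)}+\sqrt{q(1-p)}\Bigr)^2 .
$$
This extends to a positive density of paths the function $(\sqrt p+\sqrt q)^2$ found by Rost~\cite{Rost} for one path.

\section{The case of words and permutations}\label{sec:perm}

Let $\rho$ be a probability density on $\R^2$, and take $n$ independent points with this density. Reading their ordinates in the order of their abscissas, we obtain a word with distinct symbols, that is, a {\it permutation with density~$\rho$}. If the ordinates are first rounded down to multiples of $\eps/\sqrt n$, where $\eps>0$, we obtain a {\it word with density~$\rho$}. For the uniform density on the unit square, these are the models of \cite{VK77,LS} and, up to rounding, of~\cite{Biane}. In the case of permutations we put $\eps=0$.

\begin{proposition}\label{prop:words}
For words and permutations with density $\rho$, the convergence in Theorem~{\rm\ref{th:main}} holds almost surely, with $N=\sqrt n$, $\eps_1=0$, and $\eps_2=\eps$.
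\end{proposition}

\begin{proof}
The sample can be coupled with a Poisson process of intensity $n\rho$ so that they differ by at most $\sqrt n$ points on average. Take $\eps_2(N)=\eps$ for words and $\eps_2(N)=\eps_1(N)$ for permutations. Let $\eps_1(N)$ tend to zero so fast that $\sum\mu_{ij}^2\to0$ and, with probability tending to~$1$, no two points lie in the same vertical strip of tiles (nor, for permutations, in the same horizontal strip). The total variation distance between the Poisson and geometric laws with mean $\mu$ is $O(\mu^2)$. So Theorem~\ref{th:main} gives the convergence of $L_{\lceil r\sqrt n\rceil}/n$ in probability, and hence in mean. Moving one point changes $L_k$ by at most $1$, and almost sure convergence follows from McDiarmid's inequality.
\end{proof}

For permutations, $U=(\sqrt c-\sqrt{pq})_+^2$, and the function $u$ can be eliminated. For a nonnegative $g\in L^2(\R^2)$, set
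$$
\|g\|_\searrow=\sup_{\gamma,\chi}\ 2\int_\gamma(g*\chi)\sqrt{|dx\,dy|},
$$
where $\gamma$ ranges over the polygonal lines with $dx\ge0\ge dy$, and $\chi$ over the smooth compactly supported probability densities. For continuous $g$, the convolution can be omitted. Define $\|g\|_\nearrow$ in the same way with increasing lines; this is the functional of~\cite{DZ}. The set $K_r=\{g\ge0:\|g\|_\searrow\le r\}$ is convex and closed in~$L^2$. Below, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to~$L^2$.

\begin{lemma}\label{l:norms}
The functions $g\in L^2$ such that $0\le g\le\sqrt{-u_xu_y}$ for some $u\in\cH_r$ form a dense subset of~$K_r$. If $\|g\|_\searrow\le r$ and $\|h\|_\nearrow\le s$, then $2\langle g,h\rangle\le rs$.
\end{lemma}

\begin{proof}
Let $0\le g\le\sqrt{-u_xu_y}$ and $\hat u=u*\chi$. By the Cauchy--Schwarz inequality, $g*\chi\le\sqrt{-\hat u_x\hat u_y}$. Along a decreasing line, $2\sqrt{|\hat u_x\hat u_y\,dx\,dy|}\le|d\hat u|$. So $g\in K_r$.

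Conversely, let $g\in K_r$. Let $u(z)$ be the supremum of $2\int_\gamma(g*\chi)\sqrt{|dx\,dy|}$ over the decreasing lines starting at~$z$. Then $u\in\cH_r$. For $e=(-a,b)$ with $a,b>0$,
$$
u(z+\de e)-u(z)\ge2\sqrt{ab}\int_0^\de(g*\chi)(z+te)\,dt .
$$
Convolving with $\chi$ and letting $\de\to0$, we find that $\hat u=u*\chi$ satisfies $a|\hat u_x|+b\hat u_y\ge2\sqrt{ab}\,(g*\chi*\chi)$ for all $a,b>0$. This means that $g*\chi*\chi\le\sqrt{-\hat u_x\hat u_y}$, and such convolutions approximate $g$ in~$L^2$.

By density, it is enough to check the last claim for $g\le\sqrt{-u_xu_y}$ and $h\le\sqrt{v_xv_y}$ with $u\in\cH_r$, $v\in\cH^*_s$. Then $2gh\le|u_x|v_y+u_yv_x$, and Lemma~\ref{l:jacobian} applies.
\end{proof}

\begin{theorem}\label{th:perm}
Let $\la$ be the shape of a permutation of size $n$ with density $\rho$, and let $r>0$. Let $g_r$ be the point of $K_r$ nearest to $\sqrt\rho$ in $L^2$, and let $h_r=\sqrt\rho-g_r$. Then, almost surely,
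$$
\frac1n\sum_{i>r\sqrt n}\la_i\to\|h_r\|^2,\qquad
\frac{\la_{\lceil r\sqrt n\rceil}}{\sqrt n}\to\La(r):=\frac2r\langle g_r,h_r\rangle=\|h_r\|_\nearrow .
$$
Moreover, $\La(r)=s$ if and only if $\sqrt\rho=g+h$ for some $g,h\ge0$ with
\begin{equation}\label{criterion}
\|g\|_\searrow\le r,\qquad\|h\|_\nearrow\le s,\qquad2\langle g,h\rangle=rs .
\end{equation}
\end{theorem}

\begin{proof}
Put $f=\sqrt\rho$. We have $h_r\ge0$, since $\min(g_r,f)\in K_r$. By Lemma~\ref{l:norms},
$$
A(r)=\dist^2(f,K_r)=r^2\dist^2(f/r,K_1).
$$
The squared distance to a closed convex set is differentiable, and its gradient is twice the vector from the nearest point. Hence $A$ is differentiable, with $-A'(r)=\frac2r\langle g_r,h_r\rangle$. Both limits now follow from Proposition~\ref{prop:words}.

Let $s=\La(r)$. If $s=0$, then by convexity $A(r)=\inf A$. This infimum is $0$, because bounded compactly supported functions have finite norm $\|\cdot\|_\searrow$. So $h_r=0$.

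If $s>0$, let $h$ be the point nearest to $f$ in the set $\{h\ge0:\|h\|_\nearrow\le s\}$. The reflection $x\mapsto-x$ transposes the diagram, so the proportion of cells to the right of the column $s\sqrt n$ tends to $\|f-h\|^2$. Counting all the cells, we get
$$
1=rs+\|f-g_r\|^2+\|f-h\|^2=1+\bigl(rs-2\langle g_r,h\rangle\bigr)+\|f-g_r-h\|^2 .
$$
By Lemma~\ref{l:norms}, the bracket is nonnegative, so $h=h_r$ and $\|h_r\|_\nearrow\le s$. The same lemma gives $rs=2\langle g_r,h_r\rangle\le r\|h_r\|_\nearrow$. Thus $\|h_r\|_\nearrow=s$, and the pair $g_r,h_r$ satisfies~\eqref{criterion}.

Conversely, if $f=g+h$ satisfies~\eqref{criterion}, then $\langle g'-g,f-g\rangle\le0$ for all $g'\in K_r$ by Lemma~\ref{l:norms}. Hence $g=g_r$ and $\La(r)=s$.
\end{proof}

A point $(r,s)$ of the limit curve cuts the diagram into the part to the right of it, an $r\times s$ rectangle, and the part below it. The proof shows that their areas are the integrals of the three terms of $\rho=g_r^2+2g_rh_r+h_r^2$. Criterion~\eqref{criterion} also allows us to compute limit shapes in closed form.

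\begin{corollary}
Let $\phi\ge0$ be a function on $\R$ with $\int\phi^2=1$. Let $\rho(x,y)=\phi(y-x)^2$ for $|x+y|<1$, and $\rho=0$ elsewhere. Then the limit shape of a permutation with density $\rho$ is bounded by the curve
$$
r=\int_\R\bigl(\phi(t)-s/2\bigr)_+\,dt,\qquad s>0 .
$$
In particular, every convex nonincreasing function $r(s)\ge0$ on $(0,\infty)$ with integral $1$ gives a limit shape. For the uniform density on the diamond $|x|+|y|<1$, the limit shape is the triangle $r+s\le\sqrt2$, as conjectured in~{\rm\cite{Sj}}.
\end{corollary}

\begin{proof}
Fix $s>0$ for which the displayed integral $r$ is positive. On the strip $|x+y|<1$, put $g=(\phi(y-x)-s/2)_+$ and $h=\min(\phi(y-x),s/2)$; outside the strip put $g=h=0$. Apply Lemma~\ref{l:norms} to the functions
$$
u=\int_{-\infty}^{y-x}\bigl(\phi(t)-s/2\bigr)_+dt,\qquad v=\frac s2\min\bigl((x+y+1)_+,2\bigr).
$$
It gives $\|g\|_\searrow\le r$ and $\|h\|_\nearrow\le s$. Since $h=s/2$ wherever $g>0$, we have $2\langle g,h\rangle=rs$. So $\La(r)=s$ by~\eqref{criterion}.

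Given a convex function $r(s)$ as in the statement, choose $\phi$ so that the set $\{\phi>s/2\}$ has measure $-2r'(s)$ for almost all~$s$. The diamond corresponds to $\phi=1/\sqrt2$ on $(-1,1)$ and $\phi=0$ elsewhere, which gives $r=(\sqrt2-s)_+$.
\end{proof}

\end{document}
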